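\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\cC}{\mathcal C}
\newcommand{\cU}{\mathcal U}
\newcommand{\Cob}{\mathbf{Cob}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\nat}{\mathbin{\natural}}

\begin{document}
\title[Modular categories from spherical functions]{Modular categories from spherical functions\\ of the infinite mapping class group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an analogue of Thoma's theorem for the mapping class group of infinite genus and its handlebody subgroup. Every spherical function which does not vanish on the genus one splitting of the $3$-sphere is, up to an explicit sign, the normalized Reshetikhin--Turaev invariant of a unitary modular category. Only positivity and extremality are assumed. On the way we classify the unitary $(2+1)$-dimensional topological quantum field theories in the sense of Atiyah: those with a one-dimensional state space on the $2$-sphere are exactly the Reshetikhin--Turaev theories of unitary modular categories. The proof combines exchangeability of handles with the duality theorem of Doplicher and Roberts.
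\end{abstract}

\maketitle

\section*{Contents}
\noindent Introduction\\
1. Some basics of cobordisms, unitary categories and mapping class groups\\
2. Exchangeability of handles and Thoma multiplicativity\\
3. Reflection positivity from an ergodic average\\
4. Integral dimensions and the construction of state spaces\\
5. The torus algebra and coloured links\\
6. A unitary braided category from tangles\\
7. The modular closure and completion of the proofs\\
8. Quantum invariants characterized by positivity\\
References

\section*{Introduction}

Thoma's theorem \cite{Th64} lists the extremal characters of the infinite symmetric group. Gohm and K\"ostler \cite{GK10} derived it from a noncommutative de Finetti theorem, in three steps. Exchangeability makes an extremal character multiplicative. Averaging over distant points produces new operators, their limit cycles. Finally the positivity of antisymmetrizers, used as by Okounkov \cite{Ok98}, forces certain ratios to be integers. A bare positivity condition is thereby solved in terms of rigid algebraic data. Their work on braid groups \cite{GK09} and their treatment of Markov traces invite the question how far this principle reaches into low-dimensional topology. We show that it reaches the quantum invariants of $3$-manifolds, and that it characterizes them.

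In Olshanski's formulation \cite{Ol89}, Thoma's theorem describes the spherical functions of a pair of groups. Our pair is $(G,K)$, where $G=\bigcup_gG_g$ is the union of the mapping class groups of the surfaces of genus $g$ with one boundary circle, centrally extended by the Maslov cocycle, and $K$ is the handlebody subgroup. A \emph{spherical function} is an extreme point of the convex set of positive definite $K$-biinvariant functions $\Phi$ on $G$ with $\Phi(1)=1$. An element $f\in G_g$ glues two handlebodies to a closed $3$-manifold $M_f$. Let $s\in G_1$ be the element which exchanges meridian and longitude, so that $M_s=S^3$. There is a homomorphism $\varepsilon\colon G\to\{\pm1\}$ with $\varepsilon|_K=1$ and $\varepsilon(s)=-1$, see \eqref{eq:sign}.

A unitary modular category $\cC$ has a global dimension $D^2=\sum_id_i^2$, with $D>0$, and a Reshetikhin--Turaev invariant $\tau_\cC$, with $\tau_\cC(S^3)=D^{-1}$. Put
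\[
\Phi_\cC(f)=D^{1-g}\,\tau_\cC(M_f)\qquad(f\in G_g).
\]

\begin{Theorem}\label{thm:A}
The spherical functions $\Phi$ of $(G,K)$ with $\Phi(s)\neq0$ are exactly the functions $\Phi_\cC$ and $\varepsilon\Phi_\cC$, where $\cC$ is a unitary modular category. The global dimension of $\cC$ is $\Phi(s)^{-2}$.
\end{Theorem}

No representation is assumed to be finite-dimensional and no gluing law is postulated. Both come out of the proof, as do the finitely many simple objects, their fusion rules and their braiding. The second half of the argument gives a result of independent interest. Call a unitary topological quantum field theory (TQFT) \emph{simple} if it assigns a one-dimensional space to $S^2$. Every unitary TQFT is a direct sum of simple ones \cite{Sa95}.

\begin{Theorem}\label{thm:B}
Every simple unitary $(2+1)$-dimensional TQFT, with or without framing anomaly, is unitarily isomorphic to the Reshetikhin--Turaev theory of a unitary modular category.
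\end{Theorem}

Here a TQFT is understood in Atiyah's original sense \cite{At88}: it is defined on closed surfaces and on cobordisms between them, and on nothing else.

The passage from modular categories to TQFTs is due to Reshetikhin and Turaev \cite{RT91,Tu94}, following Witten \cite{Wi89}. Constructions from Heegaard splittings were given by Crane \cite{Cr91} and Kohno \cite{Ko92}. The closest converse we know is the theorem of Bartlett, Douglas, Schommer-Pries and Vicary \cite{BDSV15}. It classifies the theories which are already extended to circles, so that a category is part of the input. Juh\'asz \cite{Ju18} describes Atiyah's theories by a different kind of data, involving a representation of the mapping class group in every genus. McNamara and Wang \cite{MW26} recently used the Doplicher--Roberts theorem to recover the Hilbert spaces of a theory from a reflection positive partition function. To our knowledge it has been open whether an arbitrary unitary theory comes from a modular category. On the side of asymptotic representation theory, the closest precedents are Olshanski's pairs and Neretin's realization of double cosets of symmetric groups by combinatorial bordisms \cite{Ne15}.

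We now describe the proof. Section \ref{sec:basics} fixes conventions and states the results which we quote. The next three sections follow the three steps of \cite{GK10}. In Section \ref{sec:mult} exchangeability of handles shows that $\Phi$ is multiplicative, and so defines an invariant of $3$-manifolds. In Section \ref{sec:rp} an average over distant handles extends positivity from handlebodies to all manifolds with boundary. In Section \ref{sec:states} antisymmetrizers give finite-dimensional state spaces, and hence a unitary TQFT.

Sections \ref{sec:torus} to \ref{sec:closure} start from an arbitrary simple unitary TQFT. The difficulty is that closed surfaces do not display the fusion spaces $\Hom(X\otimes Y,Z)$ individually, and we do not try to extract them. Instead we colour links by normalized idempotents of the torus algebra and form the category of \emph{oriented} coloured tangles, which has no fusion vertices at all. The key point, Proposition \ref{prop:tangle}, is that this category is positive. It has infinitely many simple objects, but its transparent objects turn out to be bosonic, and M\"uger's modular closure \cite{Mu00} then supplies the missing vertices. Building categories from link invariants is an idea of Turaev and Wenzl \cite{TW97}, and cutting links along spheres goes back to \cite{Wi89}.

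Section \ref{sec:cons} draws some consequences. It also says what is not proved here; in particular we do not classify the spherical functions with $\Phi(s)=0$.

\section{Some basics of cobordisms, unitary categories and mapping class groups}\label{sec:basics}

\subsection*{Extended cobordisms}
Manifolds are smooth, compact and oriented. The framing anomaly is handled by the weights of Walker and Turaev, see \cite[Section IV.9]{Tu94} and \cite{GM13}. A reader who only cares about theories without anomaly may ignore all Lagrangians and weights.

An \emph{extended surface} is a closed surface $\Sigma$ with a Lagrangian subspace $\lambda\subset H_1(\Sigma;\mathbb R)$, chosen componentwise. An \emph{extended cobordism} $M\colon\Sigma_0\to\Sigma_1$ is a cobordism, up to diffeomorphism relative to the boundary, with a \emph{weight} $w(M)\in\mathbb Z$. Let $M_*\lambda_0$ be the Lagrangian of all classes in $H_1(\Sigma_1;\mathbb R)$ which are homologous in $M$ to an element of $\lambda_0$, and define $M^*\lambda_1$ symmetrically. Cobordisms are composed by gluing, with
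\begin{equation}\label{eq:weight}
w(N\circ M)=w(M)+w(N)-\mu(M_*\lambda_0,\lambda_1,N^*\lambda_2),
\end{equation}
where $\mu$ is the Maslov index. Weights add under disjoint union and connected sum. The adjoint $M^\dagger\colon\Sigma_1\to\Sigma_0$ has the opposite orientation and the opposite weight. This gives a symmetric monoidal category $\Cob$ with an involution. Bent cylinders of weight zero provide duals, the evaluation being the adjoint of the coevaluation up to the symmetry. Bending a boundary component does not change the weight. Mapping cylinders of any weight are unitary.

Call $M$ \emph{neutral} if $w(M)=0$, $M_*\lambda_0=\lambda_1$ and $M^*\lambda_1=\lambda_0$. The Maslov index vanishes when two of its arguments agree. Hence \emph{composing with a neutral cobordism does not change the weight}. This observation accounts for almost all weights below.

\begin{Definition}
A \emph{unitary TQFT} is a symmetric monoidal functor $V$ from $\Cob$ to finite-dimensional Hilbert spaces, with unitary structure isomorphisms, such that $V(M^\dagger)=V(M)^*$. Its restriction $Z$ to closed manifolds is its \emph{partition function}.
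\end{Definition}

The empty manifold of weight one is sent to a number $\zeta$ of modulus one, the \emph{anomaly}. Theories on ordinary oriented cobordisms give $\zeta=1$.

\subsection*{Unitary categories}
By a \emph{unitary braided category} we mean a C$^*$-tensor category with simple unit, conjugates, direct sums, subobjects and a unitary braiding $c$. It may have infinitely many simple objects. The standard solutions of the conjugate equations define a trace, a dimension $d$ and a twist $\theta$. A solution is standard if and only if its left and right traces agree, and also if and only if the twist computed from it is unitary \cite{LR97}. In particular unitary braided tensor functors preserve standard solutions, and therefore the invariants of coloured links. An object $Y$ is \emph{transparent} if $c_{X,Y}c_{Y,X}=1$ for all $X$. The category is \emph{modular} if it has finitely many simple objects and the matrix of Hopf link invariants is invertible.

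We quote three theorems.

\begin{Theorem}[Doplicher--Roberts \cite{DR89}]\label{thm:DR}
Suppose that the braiding of a unitary braided category is symmetric, and that the categorical dimension of every nonzero object, computed with this symmetry, is positive. Then there is a unitary symmetric tensor functor to finite-dimensional Hilbert spaces. It is unique up to a unitary monoidal natural isomorphism.
\end{Theorem}

\begin{Theorem}[M\"uger \cite{Mu00}]\label{thm:Mueger}
Let $\cU$ be a unitary braided category in which all transparent objects have trivial twist. Then there are a unitary braided category $\cC$ and a unitary braided tensor functor $F\colon\cU\to\cC$ such that every simple object of $\cC$ is a subobject of some $FY$, and
\[
\dim\Hom(FY,FY')=\sum_Ed(E)\dim\Hom(E\otimes Y,Y').
\]
The sum runs over the classes of simple transparent objects of $\cU$.
\end{Theorem}

For a framed link $L\subset S^3$ let $S^3_L$ be the result of surgery on $L$. We give it the weight prescribed by \eqref{eq:weight} when solid tori of weight zero are glued into the exterior of $L$, which has weight zero and carries the Lagrangian spanned by the meridians. Up to a sign convention this weight is the signature of the linking matrix.

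\begin{Theorem}[Reshetikhin--Turaev {\cite{RT91}, \cite[Chapter IV]{Tu94}}]\label{thm:RT}
A unitary modular category $\cC$ defines a simple unitary TQFT $V_\cC$. If $J_\cC$ is the coloured link invariant of $\cC$ and $L$ has $n$ components, then the partition function satisfies
\begin{equation}\label{eq:RT}
\tau_\cC(S^3_L)=D^{-n-1}\sum_{i_1,\dots,i_n}d_{i_1}\cdots d_{i_n}\,J_\cC(L;i_1,\dots,i_n).
\end{equation}
Moreover $\tau_\cC(S^1\times S^2)=1$ and $\tau_\cC(M\#N)=D\,\tau_\cC(M)\tau_\cC(N)$.
\end{Theorem}

\subsection*{The pair $(G,K)$}
Let $H_g$ be the boundary connected sum of $g$ solid tori. Give $\Sigma_g=\partial H_g$ the Lagrangian $\lambda_g$ spanned by the meridians, so that $H_g\colon\emptyset\to\Sigma_g$, with weight zero, is neutral. Let $\Gamma_g$ be the mapping class group of $\Sigma_g$ relative to a disc. For $f=(\phi,n)\in\Gamma_g\times\mathbb Z$ let $C(f)$ be the mapping cylinder of $\phi$ with weight $n$. The group $G_g$ is the set $\Gamma_g\times\mathbb Z$ with the multiplication for which $C(ff')=C(f)\circ C(f')$. Boundary connected sum gives homomorphisms $\natural\colon G_g\times G_h\to G_{g+h}$, and $G$ is the inductive limit along $f\mapsto f\nat1$.

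The subgroup $K_g$ consists of the pairs $(\phi,0)$ such that $\phi$ extends over $H_g$. Their cylinders are neutral. Put $K=\bigcup_gK_g$ and
\[
M_f=H_g^\dagger\circ C(f)\circ H_g\qquad(f\in G_g).
\]
The weight of $M_{(\phi,n)}$ is $n$. Every closed connected extended manifold is of the form $M_f$, and
\[
M_{kfk'}=M_f\quad(k,k'\in K_g),\qquad M_{f^{-1}}=M_f^\dagger,\qquad M_{f\nat f'}=M_f\#M_{f'}.
\]
Let $s\in G_1$ have weight zero and act on homology by a quarter turn. Then $M_s=S^3$. Since minus the identity extends over the solid torus, $s^{-1}\in sK_1$. The Reidemeister--Singer theorem states the following in this notation: if $M_f\cong M_{f'}$, then
\begin{equation}\label{eq:RS}
f\nat s^{\natural a}\ \text{ and }\ f'\nat s^{\natural b}\ \text{ lie in the same $K_h$-double coset of $G_h$}
\end{equation}
for suitable $a,b$ and $h$. The marked disc plays no role here, because the condition defining $K_h$ only involves the closed surface.

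Finally, three Lagrangians in a symplectic space of dimension $2g$ satisfy $\mu(\lambda_1,\lambda_2,\lambda_3)\equiv\sum_{i<j}(g-\dim\lambda_i\cap\lambda_j)$ modulo $2$, see \cite[Section 1.9]{LV80}. It follows that
\begin{equation}\label{eq:sign}
\varepsilon(\phi,n)=(-1)^{n+g-\dim(\lambda_g\cap\phi_*\lambda_g)}
\end{equation}
is a homomorphism on $G$. It is trivial on $K$, and $\varepsilon(s)=-1$.

\section{Exchangeability of handles and Thoma multiplicativity}\label{sec:mult}

Two adjacent solid tori in $H_g$ are exchanged by an element of $K_g$. Thus the handles form an exchangeable sequence, in the braided sense of \cite{GK09}, for every $K$-biinvariant function. As in \cite{Ol89} and \cite[Section 3]{GK10}, this turns extremality into multiplicativity.

\begin{Proposition}\label{prop:mult}
A normalized positive definite $K$-biinvariant function $\Phi$ on $G$ is spherical if and only if
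\begin{equation}\label{eq:mult}
\Phi(f\nat f')=\Phi(f)\Phi(f')\qquad(f\in G_g,\ f'\in G_h).
\end{equation}
\end{Proposition}

\begin{proof}
Let $(\pi,\xi)$ be the GNS representation of $\Phi$, and put $f'_n=1_n\nat f'$, where $1_n$ is the unit of $G_n$. For $n\ge g$, the element $f'_n$ is conjugate to $f'_g$ by an element of $K$ supported beyond the first $g$ handles. Hence
\begin{equation}\label{eq:exch}
\Phi(f'_n)=\Phi(f'),\qquad\Phi(ff'_n)=\Phi(f\nat f')\qquad(n\ge g).
\end{equation}
Each element of $G$ commutes with $f'_n$ for large $n$.

The biinvariant states are the states equal to $1$ on $K$, so they form a face of the set of all states. If $\Phi$ is spherical, $\pi$ is therefore irreducible. Every weak limit point of $\pi(f'_n)$ commutes with $\pi(G)$ and is a scalar. By \eqref{eq:exch} this scalar is $\Phi(f')$, and \eqref{eq:mult} follows.

Conversely, \eqref{eq:mult} and \eqref{eq:exch} imply that $\pi(f'_n)\to\Phi(f')$ weakly. A biinvariant state $\Phi_1$ dominated by a multiple of $\Phi$ has the form $\langle\eta,\pi(\cdot)\xi\rangle$ with $\langle\eta,\xi\rangle=1$. So $\Phi_1(f')=\lim_n\Phi_1(f'_n)=\Phi(f')$, and $\Phi$ is extremal.
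\end{proof}

Now let $\Phi$ be spherical and suppose that $\kappa=\Phi(s)$ is not zero. Since $s^{-1}\in sK$, the number $\kappa$ is real. The function $\varepsilon\Phi$ is spherical too, so we may and do assume $\kappa>0$. Put $D=\kappa^{-1}$. The central element of weight one acts in the GNS representation by a scalar $\zeta$ of modulus one. By \eqref{eq:RS} and \eqref{eq:mult}, the number
\begin{equation}\label{eq:Z}
Z(M_f)=D^{g-1}\Phi(f)\qquad(f\in G_g)
\end{equation}
depends only on the extended manifold $M_f$. If $M$ is closed, has weight $w$ and has components $M_1,\dots,M_k$, put $Z(M)=\zeta^w\prod_jZ(M_j)$, where each $M_j$ is taken with weight zero. This agrees with \eqref{eq:Z} for $k=1$.

\begin{Lemma}\label{lem:Z}
The function $Z$ is multiplicative under disjoint union and satisfies
\[
Z(M^\dagger)=\overline{Z(M)},\qquad Z(S^3)=D^{-1},\qquad Z(S^1\times S^2)=1.
\]
Removing two balls from $M$ and gluing in $S^2\times[0,1]$ multiplies $Z(M)$ by $D$.
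\end{Lemma}

\begin{proof}
The displayed formulas are immediate from \eqref{eq:Z}, because the unit of $G_1$ gives $S^1\times S^2$. Equation \eqref{eq:mult} reads $Z(M\#N)=D\,Z(M)Z(N)$ for connected $M$ and $N$. The operation in the last statement either forms the connected sum of two components or adds a summand $S^1\times S^2$. In both cases the factor is $D$.
\end{proof}

\section{Reflection positivity from an ergodic average}\label{sec:rp}

For cobordisms $M,N\colon\emptyset\to\Sigma$ put $\langle M,N\rangle=Z(M^\dagger\circ N)$, and extend this sesquilinearly to formal linear combinations. The function $Z$ is called \emph{reflection positive} if all these forms are positive semidefinite. So far positivity is only known for handlebodies. We obtain the other manifolds as averages of handlebodies of large genus, much as the limit cycles of \cite[Section 4]{GK10} are averages of cycles.

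\begin{Proposition}\label{prop:rp}
The function $Z$ of Section \ref{sec:mult} is reflection positive.
\end{Proposition}

\begin{proof}
\emph{Step 1: handlebodies.} A handlebody with boundary $\Sigma_g$, of any weight, has the form $C(f)\circ H_g$ with $f\in G_g$. We have
\[
\langle C(f)\circ H_g,\,C(f')\circ H_g\rangle=D^{g-1}\Phi(f^{-1}f').
\]
So the form is positive semidefinite on the span of the handlebodies.

\emph{Step 2: connected manifolds with connected boundary.} Mapping cylinders are unitary, so we may take $\Sigma=\Sigma_g$. Let $R\colon\Sigma_{g+h}\to\Sigma_g$ be the neutral cobordism which attaches $2$-handles along the last $h$ meridians. A connected $M$ with boundary $\Sigma_g$ arises from a handlebody by attaching $2$-handles. The attaching curves are jointly nonseparating because $\partial M$ is connected. Hence $M$ is the composite of $R$ with a handlebody of suitable weight. By adding cancelling handles we can use the same $h$ for finitely many manifolds. Thus any linear combination of such manifolds is $R\circ x$, where $x$ is a combination of handlebodies with boundary $\Sigma_{g+h}$.

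Think of $\Sigma_{g+Nh}$ as $\Sigma_g$ with $N$ blocks of $h$ further handles. For $1\le j\le N$ let $A_j\colon\Sigma_{g+h}\to\Sigma_{g+Nh}$ be the neutral cobordism which identifies the last $h$ handles with the $j$-th block and attaches the $1$-handles of all other blocks. Then $A_j\circ x$ is again a combination of handlebodies.

Attaching a $1$-handle, and then a $2$-handle along its belt circle, adds a connected summand $S^1\times S^2$. Handles in different blocks can be attached in either order. Therefore
\begin{align*}
A_j^\dagger\circ A_j&=\mathrm{id}\ \#\ (N-1)h\,(S^1\times S^2),\\
A_j^\dagger\circ A_k&=(R^\dagger\circ R)\ \#\ (N-2)h\,(S^1\times S^2)\qquad(j\ne k).
\end{align*}
All weights are zero, as all these cobordisms are neutral. Step 1 and Lemma \ref{lem:Z} give
\[
0\le\Big\langle\sum_jA_jx,\sum_kA_kx\Big\rangle
=ND^{(N-1)h}\langle x,x\rangle+N(N-1)D^{(N-2)h}\langle Rx,Rx\rangle .
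\]
Divide by $N(N-1)D^{(N-2)h}$ and let $N\to\infty$. This yields $\langle Rx,Rx\rangle\ge0$.

\emph{Step 3: the general case.} Closed components only contribute scalar factors, which settles $\Sigma=\emptyset$. If $\Sigma$ has $m+1$ components, join them by $m$ one-handles. This defines a connected neutral cobordism $W\colon\Sigma\to\Sigma'$ with $\Sigma'$ connected. The cobordism $W^\dagger\circ W$ arises from the identity by $m$ operations as in Lemma \ref{lem:Z}. So $\langle W\circ M,W\circ N\rangle=D^m\langle M,N\rangle$. Apart from closed components $W\circ M$ is connected, and Step 2 applies.
\end{proof}

\section{Integral dimensions and the construction of state spaces}\label{sec:states}

The following statement is essentially a special case of the reconstruction theorem of McNamara and Wang \cite{MW26}. We give a proof in our setting. It begins with the universal construction of \cite{BHMV95}, and its integrality step is the argument of \cite{Ok98} and \cite[Section 7]{GK10}.

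\begin{Proposition}\label{prop:states}
Let $Z$ be a function on closed extended $3$-manifolds which is multiplicative under disjoint union, with $Z(\emptyset)=1$, and reflection positive. Then $Z$ is the partition function of a unitary TQFT. This TQFT is unique up to a unitary monoidal natural isomorphism.
\end{Proposition}

\begin{proof}
Take complex linear combinations of the morphisms of $\Cob$ and adjoin direct sums. For an endomorphism $f$ let $\tr f$ be the value of $Z$ on its categorical trace. Bending all incoming boundary shows that $\tr(f^\dagger f')$ is a positive semidefinite form on each morphism space. By the Cauchy--Schwarz inequality, its null vectors are the $f$ with $\tr(f'f)=0$ for all $f'$. They form a tensor ideal which is closed under $\dagger$. The quotient is a symmetric monoidal $*$-category with duals and with faithful positive traces. Its unit is simple because $Z$ is multiplicative.

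We claim that $\End(X)$ is finite-dimensional for each object $X$ of the quotient. Put $d=\tr1_X$. The antisymmetrizer $a_n\in\End(X^{\otimes n})$ is a projection, so
\[
0\le\tr a_n=\frac{d(d-1)\cdots(d-n+1)}{n!}\qquad(n\ge1).
\]
This forces $d\in\mathbb N_0$, and then $a_{d+1}=0$ by faithfulness. For $f\in\End(X)$, take the partial trace of $a_{d+1}(f^{\otimes d}\otimes1)$ over the first $d$ factors. The result is a polynomial in $f$ of degree $d$ with leading coefficient $(-1)^d/(d+1)$, and it vanishes.

A selfadjoint element thus generates a finite-dimensional $*$-algebra with a faithful positive trace, and it is a linear combination of orthogonal projections. Also, an orthogonal family of nonzero projections has at most $d$ members. Choose a decomposition $1=p_1+\dots+p_r$ with $r$ maximal. Then $p_i\End(X)p_i=\mathbb Cp_i$, since otherwise $p_i$ could be split. If $x,y\in p_i\End(X)p_j$ and $x\ne0$, then $x^\dagger x$ is a nonzero multiple of $p_j$, and $yx^\dagger x\in\mathbb Cx$. So $y\in\mathbb Cx$. Hence $\dim\End(X)\le d^2$. Taking direct sums for $X$ we see that all morphism spaces are finite-dimensional.

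After adjoining subobjects we obtain a unitary braided category with symmetric braiding. The categorical dimensions are traces of projections and so are positive. Theorem \ref{thm:DR} provides a functor to Hilbert spaces, and its restriction to $\Cob$ is a unitary TQFT with partition function $Z$.

Conversely, any such TQFT $V$ satisfies $\operatorname{Tr}(V(f)^*V(f))=\tr(f^\dagger f)$. So it annihilates the null vectors and extends to the category just constructed. Uniqueness now follows from Theorem \ref{thm:DR}.
\end{proof}

For the function $Z$ of Section \ref{sec:mult} we have $\dim V(S^2)=Z(S^1\times S^2)=1$. Its TQFT is therefore simple.

\section{The torus algebra and coloured links}\label{sec:torus}

From here on $V$ is an arbitrary simple unitary TQFT, with partition function $Z$ and anomaly $\zeta$. The vector $b\in V(S^2)$ of the ball is not zero, because the identity of $S^2$ is obtained by gluing a ball into another cobordism. Hence $Z(S^3)=\|b\|^2>0$, and we put $D=Z(S^3)^{-1}$. Also $Z(S^1\times S^2)=\dim V(S^2)=1$.

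Let $T$ be the boundary of $S^1\times B^2$, with longitude $\ell=S^1\times\{1\}$ and meridian $m=\{1\}\times\partial B^2$. Give $T$ the Lagrangian spanned by $m$. Multiplying a pair of pants and a disc by the circle $m$ gives cobordisms of weight zero
\[
\nabla\colon T\sqcup T\to T,\qquad \Delta=\nabla^\dagger,\qquad u\colon\emptyset\to T.
\]
Thus $u$ is the solid torus in which $\ell$ bounds a disc. Both $\nabla$ and $\Delta$ are neutral. So the relations of a commutative Frobenius algebra, which hold for surfaces, hold for $\nabla,\Delta,u$ in $\Cob$. We use the same letters for their images under $V$.

\begin{Lemma}\label{lem:torus}
There are an orthonormal basis $(v_i)_{i\in I}$ of $V(T)$ and numbers $r_i>0$ with $\sum_ir_i^2=1$ such that
\[
\nabla(v_i\otimes v_j)=\delta_{ij}r_i^{-1}v_i,\qquad\Delta v_i=r_i^{-1}v_i\otimes v_i,\qquad u=\sum_ir_iv_i.
\]
\end{Lemma}

\begin{proof}
By the Frobenius relation the adjoint of a multiplication operator is a module map, and hence again a multiplication operator. So $V(T)$ is a commutative C$^*$-algebra whose minimal idempotents $e_i$ are mutually orthogonal vectors. Put $r_i=\|e_i\|$ and $v_i=e_i/r_i$. The three formulas follow, and $\sum_ir_i^2=\|u\|^2=Z(S^1\times S^2)=1$.
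\end{proof}

We call the elements of $I$ \emph{colours}. Let $L$ be a framed oriented link, with components coloured $i_1,\dots,i_n$, in the interior of $M\colon\Sigma_0\to\Sigma_1$. Its exterior $E(L)$ is a cobordism $\Sigma_0\sqcup T^{\sqcup n}\to\Sigma_1$, to which we give the weight of $M$. Define
\[
V(M,L)x=V(E(L))\,(x\otimes v_{i_1}\otimes\dots\otimes v_{i_n})\qquad(x\in V(\Sigma_0)).
\]
For closed $M$ we write $Z(M,L)$. For links in the $3$-sphere of weight zero put
\[
J(L)=D\,Z(S^3,L),\qquad d_i=Dr_i .
\]
Then $\sum_id_i^2=D^2$.

\begin{Lemma}\label{lem:links}
\leavevmode
\begin{enumerate}
\item $V(N\circ M,L'\cup L)=V(N,L')V(M,L)$.
\item $V(M,L)^*=V(M^\dagger,L^\dagger)$, where $L^\dagger$ is $L$ with reversed orientation.
\item $J$ is multiplicative under split union, $J(\emptyset)=1$, and the unknot with framing zero and colour $i$ has the value $d_i$.
\item Let $L_0\cup L_1\subset S^3$ be a framed oriented link in which $L_1$ is coloured. Summing over all colourings $i_1,\dots,i_n$ of $L_0$, we have
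\[
\sum r_{i_1}\cdots r_{i_n}\,Z(S^3,L_0\cup L_1)=Z(S^3_{L_0},L_1).
\]
\item The matrix $(D^{-1}S_{ij})$ is unitary, where $S_{ij}$ is the value of $J$ on the positive Hopf link with colours $i,j$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Exteriors compose to exteriors. The weights agree because the tubular neighbourhoods, which are neutral solid tori, can be glued back before or after composing.

(2) The cobordism $\beta=u^\dagger\circ\nabla$ is a bent cylinder which reverses $\ell$ and preserves $m$. Turning the outgoing tori of $E(L)^\dagger$ around with $\beta$ gives the exterior of $L^\dagger$ in $M^\dagger$. By Lemma \ref{lem:torus} we have $\beta(v_i\otimes x)=\langle v_i,x\rangle$, and the formula follows.

(3) The space $V(S^2)$ is spanned by $b$, and $\|b\|^2=D^{-1}$. This gives multiplicativity. The exterior of the unknot is $u^\dagger$, and $\langle u,v_i\rangle=r_i$.

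(4) Surgery glues a copy of $u=\sum_ir_iv_i$ to each boundary torus of $E(L_0)$. Now apply (1).

(5) The exterior of the Hopf link is $T\times[0,1]$. So it equals $\beta\circ(1\sqcup C)$ for a mapping cylinder $C$ of suitable weight. Hence $D^{-1}S_{ij}=\langle v_i,V(C)v_j\rangle$, and $V(C)$ is unitary.
\end{proof}

Suppose next that $M$ is closed and that a $2$-sphere $Q\subset M$, separating or not, meets $L$ transversally in exactly two points. Assume that they have opposite signs and the same colour $i$. Choose an arc $\alpha$ in the annulus $Q\cap E(L)$ which joins the framing longitudes at its two ends. Cut $M$ along $Q$ and cap off both sides with balls. In each ball close up the link by an unknotted arc, whose framing longitude runs along a copy of $\alpha$. Denote the result by $(M',L')$ and give $M'$ the weight of $M$.

\begin{Lemma}\label{lem:sphere}
In this situation $Z(M,L)=r_i^{-1}Z(M',L')$.
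\end{Lemma}

\begin{proof}
Let $N$ be a regular neighbourhood in $E(L)$ of the union of the annulus $Q\cap E(L)$ and the one or two boundary tori which it meets. The two intersection points have opposite signs, so the oriented meridians bounding the annulus are parallel in it. Therefore $N$ is the product of the meridian circle with a pair of pants. This pair of pants consists of collars of the framing longitudes and a band along $\alpha$.

The closure of $E(L)\setminus N$ is diffeomorphic to $E(L)$ cut along the annulus. This is $E(L')$, because a ball minus an unknotted arc only adds a collar to the annulus. The longitudes and meridians of $L'$ are those given by the product structure of $N$.

If the two points lie on different components of $L$, then $L'$ has one component fewer and $E(L)=E(L')\circ(\nabla\sqcup\mathrm{id})$. If they lie on the same component, then $L'$ has one component more and $E(L)=E(L')\circ(\Delta\sqcup\mathrm{id})$. These equations respect the weights, since $\nabla$ and $\Delta$ are neutral. By Lemma \ref{lem:torus} we obtain the factor $r_i^{-1}$ in both cases.
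\end{proof}

The factor is the same in the two cases precisely because the idempotents were normalized to unit vectors. Everything in the next section depends on this.

\section{A unitary braided category from tangles}\label{sec:tangles}

Consider the linear span of the ribbon category of framed oriented tangles with colours in $I$. Its objects are words of signed colours. For a tangle $t$ let $t^\dagger$ be its reflection in a horizontal plane, with all orientations reversed. For an endomorphism $t$ let $\tr t$ be the value of $J$ on its closure.

\begin{Proposition}\label{prop:tangle}
On each morphism space the form $\tr(t^\dagger t')$ is positive semidefinite and has finite rank.
\end{Proposition}

\begin{proof}
By bending strands we may assume that the source is the empty word. We then regard $t$ and $t'$ as tangles in a ball, with a fixed set of endpoints on its boundary. If there is any such tangle, each colour occurs equally often with both signs. Fix once and for all a matching of the positive endpoints with negative endpoints of the same colour. Let $i_1,\dots,i_n$ be the colours of the matched pairs.

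Attach a $1$-handle to the ball at each matched pair. This gives a handlebody $H$, which is neutral when $\partial H$ carries the Lagrangian spanned by the belt circles. Adding the framed cores of the handles to a tangle $t$ gives a coloured link $\hat t\subset H$. Neither $H$ nor the cores depend on $t$. Put
\[
\psi_t=V(H,\hat t\,)1\in V(\partial H).
\]
By Lemma \ref{lem:links}(1) and (2),
\[
\langle\psi_t,\psi_{t'}\rangle=Z\big(H^\dagger\circ H,\ \hat t^{\,\dagger}\cup\hat t'\big),
\]
where the double $H^\dagger\circ H$ has weight zero.

The cocore disc of the $k$-th handle and its mirror image form a $2$-sphere in the double. It meets the link in two points of opposite sign, both of colour $i_k$. We apply Lemma \ref{lem:sphere} to these $n$ disjoint spheres in turn, with arcs $\alpha$ which are invariant under the reflection. Cutting and capping removes the handles and leaves the double of the ball. Each endpoint of $t'$ is now joined to the corresponding endpoint of $t^\dagger$. The joining arcs acquire no twist, because their framings are invariant under the reflection. So the resulting link in $S^3$ is $t^\dagger t'$, and
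\[
\tr(t^\dagger t')=D\,r_{i_1}\cdots r_{i_n}\,\langle\psi_t,\psi_{t'}\rangle .
\]
The constant is positive and independent of $t$ and $t'$. Hence the form is a positive multiple of a Gram form in the finite-dimensional Hilbert space $V(\partial H)$.
\end{proof}

Note that $t$ and $t'$ may connect their endpoints in different ways. It is for such pairs that both cases of Lemma \ref{lem:sphere} are needed.

As in Section \ref{sec:states}, the null vectors form a tensor ideal closed under $\dagger$. Divide by it, and adjoin direct sums and subobjects. Call the resulting category $\cU$, and let $X_i$ be the object given by one upward strand of colour $i$.

\begin{Corollary}\label{cor:U}
$\cU$ is a unitary braided category. The objects $X_i$ are simple, they generate $\cU$ together with their conjugates, and $d(X_i)=d_i$. The invariant in $\cU$ of a link coloured by the $X_i$ is $J$.
\end{Corollary}

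\begin{proof}
The morphism spaces are finite-dimensional and the involution is positive, so $\cU$ is a C$^*$-category. Its unit is simple by Lemma \ref{lem:links}(3). The reflection of a crossing is its inverse, so the braiding is unitary. Cups and caps are mutually adjoint and solve the conjugate equations. They are standard solutions, because the left and right closures of a tangle are isotopic. This identifies the dimensions and the link invariant.

For tangles $t,t'$ from $X_i$ to $X_i$, apply Lemma \ref{lem:sphere} to a sphere separating $t$ from $t'$ in the closure of $t't$. It gives $\tr(t't)=d_i^{-1}\tr(t')\tr(t)$. So $t=d_i^{-1}\tr(t)1$ in $\cU$, and $X_i$ is simple.
\end{proof}

\section{The modular closure and completion of the proofs}\label{sec:closure}

The category $\cU$ is graded by the free abelian group on $I$, so it is far from modular. We now identify its transparent objects and remove them. The two handle slides in the next proof are familiar from skein theory, see \cite{Li93}.

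For $a\in\{0,1\}$ and an object $Y$, let $k_Y^a\in\End(Y)$ be $D^{-2}\sum_id_i$ times the diagram in which an unknot with framing $a$ and colour $i$ encircles $Y$. These morphisms are natural in $Y$. We write $k^a_{\mathbf 1}$ for the scalars attached to the unit object.

\begin{Lemma}\label{lem:kill}
The morphism $k^0_Y$ is the projection onto the largest transparent subobject of $Y$. Every transparent object of $\cU$ has trivial twist.
\end{Lemma}

\begin{proof}
By Lemma \ref{lem:links}(4), a component with the formal colour $\sum_id_iX_i$ acts as a surgery curve. Sliding a coloured strand over it is an isotopy in the surgered manifold, and so does not change $J$. A morphism of $\cU$ between words is determined by its traces against tangles. Hence the same move is valid inside morphisms.

Let $Y$ be a word. Sliding a neighbouring strand $X_j$ over the loop of framing $0$, and sliding all strands of $Y$ off the loop of framing $1$, we obtain respectively
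\begin{equation}\label{eq:slides}
c_{Y,X_j}c_{X_j,Y}\,(1\otimes k_Y^0)=1\otimes k_Y^0,\qquad k^1_Y=k^1_{\mathbf 1}\,\theta_Y^{-1}.
\end{equation}
By naturality both identities hold for all objects $Y$.

Let $Y$ be simple. If the scalar $k_Y^0$ is not zero, then $Y$ has trivial monodromy with every $X_j$. These objects generate $\cU$, so $Y$ is transparent. If conversely $Y$ is transparent, the loops can be pulled off, and $k_Y^a=k^a_{\mathbf 1}$. Now $k^0_{\mathbf 1}=D^{-2}\sum_id_i^2=1$, which proves the first statement.

Surgery on the unknot of framing $1$ gives $S^3$ with weight $\pm1$. So Lemma \ref{lem:links}(4) yields $k^1_{\mathbf 1}=\zeta^{\pm1}D^{-1}\neq0$. For transparent $Y$, the second identity in \eqref{eq:slides} therefore gives $\theta_Y=1$.
\end{proof}

Thus Theorem \ref{thm:Mueger} applies. Let $F\colon\cU\to\cC$ be the functor which it provides.

\begin{Proposition}\label{prop:modular}
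The objects $FX_i$, $i\in I$, represent the classes of simple objects of $\cC$ without repetition. The category $\cC$ is modular, its global dimension is $D^2$, and $J_\cC=J$.
\end{Proposition}

\begin{proof}
Write $S(Y,X)=\tr(c_{X,Y}c_{Y,X})$, so that $S(X_i,X_j)=S_{ij}$. A loop coloured $Y$ around the simple object $X_k$ is the scalar $S(Y,X_k)/d_k$. This scalar is multiplicative in $Y$. Since the braiding is unitary, it is conjugated when $Y$ is replaced by $\bar Y$. Theorem \ref{thm:Mueger} and Lemma \ref{lem:kill} now give
\begin{equation}\label{eq:hom}
\dim\Hom(FY,FY')=\tr k^0_{Y'\otimes\bar Y}
=D^{-2}\sum_{k\in I}\overline{S(Y,X_k)}\,S(Y',X_k).
\end{equation}
The matrix $(D^{-1}S_{ij})$ is unitary by Lemma \ref{lem:links}(5). So $\dim\Hom(FX_i,FX_j)=\delta_{ij}$, which means that the $FX_i$ are simple and pairwise inequivalent. Parseval's identity turns \eqref{eq:hom} into
\[
\dim\End(FY)=\sum_{i\in I}\big(\dim\Hom(FX_i,FY)\big)^2 .
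\]
Hence $FY$ contains no simple object other than the $FX_i$, and these are all the simple objects of $\cC$. The functor $F$ preserves link invariants. So $J_\cC=J$, the dimensions are the $d_i$, and the Hopf link matrix is the invertible matrix $(S_{ij})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $V$ be a simple unitary TQFT and let $\cC$ be as above. For a framed link $L$ with $n$ components, Lemma \ref{lem:links}(4), Proposition \ref{prop:modular} and \eqref{eq:RT} give
\[
Z(S^3_L)=D^{-n-1}\sum_{i_1,\dots,i_n}d_{i_1}\cdots d_{i_n}J(L;i_1,\dots,i_n)=\tau_\cC(S^3_L).
\]
The empty link and the unknot of framing $1$ give $S^3$ with weights $0$ and $\pm1$. So $V$ and $V_\cC$ have the same anomaly. By the Lickorish--Wallace theorem every closed connected $3$-manifold is some $S^3_L$. Consequently $Z=\tau_\cC$ on all closed extended manifolds. The partition function of a unitary TQFT satisfies the hypotheses of Proposition \ref{prop:states}, and the uniqueness statement there gives $V\cong V_\cC$.
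\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $\Phi$ be spherical with $\Phi(s)\ne0$. After multiplying by $\varepsilon$ if necessary, we have $\Phi(s)=D^{-1}>0$. By Lemma \ref{lem:Z} and Propositions \ref{prop:rp} and \ref{prop:states}, the function $Z$ of \eqref{eq:Z} is the partition function of a simple unitary TQFT. Theorem \ref{thm:B} gives $Z=\tau_\cC$, where $\cC$ has global dimension $Z(S^3)^{-2}=D^2$. Then \eqref{eq:Z} says that $\Phi=\Phi_\cC$.

Conversely let $\cC$ be a unitary modular category and put $\xi_g=V_\cC(H_g)1$. Then
\[
\Phi_\cC(f)=D^{1-g}\big\langle\xi_g,V_\cC(C(f))\xi_g\big\rangle\qquad(f\in G_g)
\]
is positive definite and $K_g$-biinvariant. By Theorem \ref{thm:RT} it is normalized and satisfies \eqref{eq:mult}. In particular it is compatible with the inclusions $G_g\subset G_{g+1}$. So $\Phi_\cC$ and $\varepsilon\Phi_\cC$ are spherical by Proposition \ref{prop:mult}, and their values at $s$ are $\pm D^{-1}$.
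\end{proof}

\section{Quantum invariants characterized by positivity}\label{sec:cons}

Thoma's characters are the multiplicative positive definite class functions. The same two properties single out the unitary quantum invariants.

\begin{Corollary}
Let $Z$ be an invariant of closed connected extended $3$-manifolds with $Z(S^3)>0$ and $Z(S^1\times S^2)=1$. Then $Z=\tau_\cC$ for a unitary modular category $\cC$ if and only if
\begin{enumerate}
\item $Z(M\#N)Z(S^3)=Z(M)Z(N)$ for all $M$ and $N$, and
\item $f\mapsto Z(M_f)$ is positive definite on $G_g$ for every $g$.
\end{enumerate}
\end{Corollary}

\begin{proof}
Under these conditions $\Phi(f)=Z(S^3)^{g-1}Z(M_f)$ is a normalized, positive definite, biinvariant and multiplicative function on $G$, with $\Phi(s)=Z(S^3)>0$. Apply Proposition \ref{prop:mult} and Theorem \ref{thm:A}. The converse was shown in the proof of Theorem \ref{thm:A}.
\end{proof}

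In \cite[Section 6]{GK10} positivity forces a spectrum which can only accumulate at zero. Here the whole set of spherical functions behaves in that way.

\begin{Corollary}
For each $\delta>0$ only finitely many spherical functions satisfy $|\Phi(s)|\ge\delta$. If $\Phi(s)\ne0$ and $(\pi,\xi)$ is the GNS representation of $\Phi$, then $\pi(G_g)\xi$ spans a finite-dimensional space for every $g$.
\end{Corollary}

\begin{proof}
If $D\le\delta^{-1}$, then the number of simple objects and all fusion coefficients are bounded. By Ocneanu rigidity \cite{ENO05} a fusion ring is realized by only finitely many braided categories. For the second statement, note that $\Phi|_{G_g}$ is a matrix coefficient of $V_\cC(\Sigma_g)$, possibly twisted by $\varepsilon$.
\end{proof}

The universal pairing of $3$-manifolds is positive \cite{CFW10}, and so it puts no obstacle in the way of separating manifolds by unitary TQFTs. Nevertheless this is impossible.

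\begin{Corollary}
There are closed connected $3$-manifolds which are not diffeomorphic and on which every unitary TQFT takes the same value.
\end{Corollary}

\begin{proof}
Funar \cite{Fu13} found torus bundles $M$ and $N$, with nonisomorphic fundamental groups, which have the same Turaev--Viro invariant for every spherical fusion category. For a unitary modular category that invariant is $|\tau_\cC|^2$ \cite[Chapter VII]{Tu94}. Hence every $\tau_\cC$ takes the same value on $M\#M^\dagger$ and $N\#N^\dagger$. These manifolds are different by uniqueness of the prime decomposition. Theorem \ref{thm:B} extends the conclusion from the $\tau_\cC$ to all simple unitary theories, and hence to their direct sums.
\end{proof}

\begin{Remark}
The hypothesis $\Phi(s)\ne0$ cannot be omitted. For any $\zeta$ of modulus one, define $\Phi(\phi,n)=\zeta^n$ if $(\phi,0)\in K$, and $\Phi=0$ elsewhere. This is a character of a subgroup extended by zero, so it is positive definite. It is multiplicative, because $\phi\nat\phi'$ extends over the handlebody exactly when $\phi$ and $\phi'$ do. It is therefore spherical, and it plays the part of the regular character in Thoma's list. We do not classify the spherical functions which vanish at $s$. Nor do we classify the extremal characters of $G$ itself, or decide when two modular categories give the same function. Positivity is used in Sections \ref{sec:torus} to \ref{sec:closure} as well, so nothing is claimed about TQFTs which are not unitary.
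\end{Remark}

\end{document}
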